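\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.54cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}

\title{\bf Unbounded minimizers of quasiconvex integrals\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

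\begin{document}
\maketitle

\begin{abstract}
Minimizers of coercive variational integrals with $p$-growth on planar domains are H\"older
continuous if $p\geq2$. We show that this fails for every $1<p<2$, even for smooth, strongly
quasiconvex integrands which depend on the gradient alone. We construct such an integrand and
analytic boundary values for which every minimizer is unbounded near an interior point. The rate
of blow-up can be arbitrarily close to the limit set by Sobolev's embedding, and the singularity
survives all small perturbations of the integrand and of the boundary values.
\end{abstract}

\section{Introduction}

This paper deals with the continuity of minimizers $u\in W^{1,p}(\Omega,\R^N)$ of autonomous
integrals
\begin{equation}\label{functional}
\mathcal F[w]:=\int_\Omega F(Dw)\,dx ,
\end{equation}
where $\Omega\subset\R^n$ is a bounded domain, $p>1$, and our main interest is in $n=2$. With
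$\jap z:=(1+|z|^2)^{1/2}$, we impose the usual conditions of smoothness, coercivity and strong
quasiconvexity:
\begin{equation}\label{ass}
\left\{\quad\begin{array}{l}
F\in C^\infty(\R^{N\times n})\quad\text{and}\quad |D^kF(z)|\le L\jap z^{p-k}\ \text{ for }k=0,1,2,\\[1mm]
F(z)\ge\nu\jap z^p,\\[1mm]
z\mapsto F(z)-\nu\jap z^p\ \text{ is quasiconvex},
\end{array}\right.
\end{equation}
for some $L\ge\nu>0$. Recall that a continuous function $g$ is quasiconvex if
$\int[g(z+D\varphi)-g(z)]\,dx\ge0$ for all $z$ and all $\varphi\in C_c^\infty(\R^n,\R^N)$.

Let us first summarize what is known. Under \eqref{ass} minimizers exist, and they are smooth
outside a relatively closed null set. This is due to Evans \cite{Eva86} for $p\ge2$ and to Carozza,
Fusco and Mingione \cite{CFM98} for $p<2$. For $p\ge2$ the singular set has dimension less than
$n$, by recent work of De Filippis, Kristensen, Mingione and Strong \cite{DKMS26}. Singularities
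occur for $n\ge3$ already with convex integrands, and for $n\ge5$ minimizers may be unbounded;
see \v Sver\'ak and Yan \cite{SY02} and Mooney and Savin \cite{MS16}.

The plane is more rigid. By higher integrability \cite{GG82} a minimizer belongs to
$W^{1,s}_{\rm loc}$ for some $s>p$, so it is H\"older continuous if $p\ge2$, and also if $p$ is
close to $2$ in terms of $L/\nu$. Beck \cite{Bec09} investigated the remaining subquadratic range
and showed that $x/|x|$ solves an elliptic system $\operatorname{div}a(u,Du)=0$ with $p$-growth,
for each $p\in(1,2)$. Her example is not known from that construction to be a minimizer, and the
dependence on $u$ is indispensable in it: for strongly convex integrands $F(Du)$, planar minimizers
are smooth for all $p>1$.

For quasiconvex integrands with quadratic growth there are Lipschitz extremals and strong local
minimizers in the plane which are nowhere $C^1$ \cite{MS03,KT03}. The first singular
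\emph{minimizer} was found only recently by Guerra and Tione \cite{GT26}. It is a Lipschitz map
into $\R^6$ whose gradient is discontinuous at one point, and its minimality rests on
polyconvexity. A discontinuity of $u$ itself cannot be obtained in this way. Indeed, it requires
$p<2$, and polyconvex functions of subquadratic growth are convex. Non-convex quasiconvex functions
of subquadratic growth do exist \cite{Sve91}, and we show that they suffice to destroy continuity,
and even boundedness.

Let $B\subset\R^2$ be the unit disc. We call $u\in W^{1,p}(B,\R^N)$ a \emph{$Q$-minimizer} if
$\int_{B'}F(Du)\le Q\int_{B'}F(Du+D\varphi)$ for all discs $B'\subset B$, including $B$ itself, and
all $\varphi\in W^{1,p}_0(B',\R^N)$.

\begin{theorem}\label{main}
Let $p\in(1,2)$ and $0<\beta<\frac2p-1$. There exist an integrand $F\colon\R^{4\times2}\to\R$
satisfying \eqref{ass} and a map $U\in W^{1,p}(B,\R^4)$, real analytic on $\R^2\setminus\{0\}$,
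with the following property: for every minimizer $u$ of \eqref{functional} in
$U+W^{1,p}_0(B,\R^4)$ there is a point $x_0\in B$ with
\begin{equation}\label{blowup}
\lim_{r\to0}\ r^\beta\fint_{B_r(x_0)}|u|\,dx=\infty .
\end{equation}
Moreover, there are $Q>1$ and $\eps_0>0$ such that the same is true for every $Q$-minimizer whose
$W^{1,p}$-distance from $U+W^{1,p}_0(B,\R^4)$ is less than $\eps_0$.
\end{theorem}

Thus $p\ge2$ is exactly the range in which \eqref{ass} implies continuity of planar minimizers.
The range of $\beta$ is optimal as well, since the averages in \eqref{blowup} are $O(r^{1-2/p})$
for any map in $W^{1,p}$. In particular, given $s>p$, one can arrange that no minimizer lies in
$W^{1,s}_{\rm loc}$. We also record two consequences.

\begin{corollary}\label{cor}
Let $p\in(1,2)$.

\emph{(i)} For $F$ as in Theorem~\ref{main} there is $\eps>0$ such that \eqref{blowup} holds, at
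some point, for every minimizer of $\int_Bf(x,w,Dw)\,dx$ with boundary values $\eps$-close to $U$
in $W^{1,p}$, whenever $f$ is a Carath\'eodory function with $|f(x,u,z)-F(z)|\le\eps\jap z^p$.

\emph{(ii)} For all $n\ge2$ and $N\ge4$ there is an integrand satisfying \eqref{ass} with a
minimizer which is unbounded near every point of an $(n-2)$-dimensional set.
\end{corollary}

We now explain the mechanism. For $\alpha$ slightly larger than $1-2/p$, the map
$|x|^{\alpha-1}x$ belongs to $W^{1,p}$, and its energy is spread over very many scales. It is an
equality case for Burkholder's functional \cite{BM97,AIPS12}. On Hessians this functional is tied
to \v Sver\'ak's quasiconvex function $\det M\,\one_{\{M>0\}}$ \cite{Sve92} by an integration over
levels; see Baernstein and Montgomery-Smith \cite{BM97} and Guerra \cite{Gue26}, who proved its
quasiconvexity on symmetric matrices. We use this connection as a substitute for null Lagrangians,
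and prove in Section~\ref{sec-est} the version with a remainder term that we need.

A single radial map cannot serve as an example. It is affine on circles, so its pole can be removed
without raising the energy. We therefore couple two copies, one adapted to circles and one to
ellipses, by penalizing the distance from the joint range of their gradients. (In \cite{GT26}, too,
the integrand is built around the range of a gradient, by different means.) Section~\ref{sec-rig}
shows that the coupled problem has no equality cases other than poles and affine maps. In
Section~\ref{sec-pers} we deduce that a map which is close to a pole and has almost optimal energy
is much closer to a pole on some smaller disc. This statement is stable under perturbation and can
be iterated. It allows us, in Section~\ref{sec-ex}, to pass to the quasiconvex envelope and to make
it smooth and strongly quasiconvex without losing the singularity.

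Some notation: $B_r(x)$ is the open disc, $B_r=B_r(0)$, and $(f)_E=\fint_Ef$ is the mean value. We
write $\Sy$ for the symmetric $2\times2$ matrices, $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for
the operator norm, and $t^\pm=\max\{\pm t,0\}$. Unless indicated otherwise, positive constants
$c,C$ depend only on $p$. It is essential that they do not depend on the parameter $\delta$
introduced below.

\section{Some estimates via touching paraboloids}\label{sec-est}

We fix $p\in(1,2)$ and exponents $1<q_0<q<p$ with $q\ge2p-2$. For
$0\le\delta\le\delta_0:=1-p/2$ we set
\[
\alpha:=1-\frac{2-\delta}p,\qquad h(x):=\frac{|x|^{1+\alpha}}{1+\alpha}.
\]
Then $\alpha$ ranges over a compact subset of $(-1,0)$, and $D^2h$ takes values in the cone
\[
K^0:=\big\{\lambda\big(I-(1-\alpha)\,n\otimes n\big):\lambda\ge0,\ |n|=1\big\},
\]
with $\lambda=|x|^{\alpha-1}$ and $n=x/|x|$. We put $S_1:=I$,
$S_2:=\operatorname{diag}(2,\frac12)$ and
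\[
H:=(h\circ S_1,\,h\circ S_2),\qquad U:=\nabla H\colon\R^2\setminus\{0\}\to\R^4,\qquad
K:=\{D^2H(x):x\ne0\}\cup\{0\}\subset\Sy^2 .
\]
For $A=(A_1,A_2)\in\Sy^2$ let $\hat A_i:=S_i^{-1}A_iS_i^{-1}$ and
$\lambda_i=\lambda_i(A):=\|\hat A_i\|$. On the closed cone $K$ we have
$\hat A_i=\lambda_i(I-(1-\alpha)n_i\otimes n_i)$, either of $A_1,A_2$ determines $A$, and the
quantities $\lambda_i$, $\tr\hat A_i$, $|A|$ are all comparable. Since $|x_1|\ge|x_2|$ implies
$|S_2x|^2\ge\frac{17}8|x|^2$, and symmetrically for $S_2^{-1}$, we also have on $K$
\begin{equation}\label{arcs}
|n_1\cdot e_1|\ge|n_1\cdot e_2|\ \Rightarrow\ \lambda_2\le\tfrac34\lambda_1,\qquad\quad
|n_2\cdot e_2|\ge|n_2\cdot e_1|\ \Rightarrow\ \lambda_1\le\tfrac34\lambda_2 .
\end{equation}
Our basic integrand is
\[
W(A):=\delta\,(\lambda_1^p+\lambda_2^p)+\Lambda_0\,d(A),\qquad d(A):=|A|^{p-1}\dist(A,K),
\]
where $\Lambda_0=\Lambda_0(p)$ is fixed in Proposition~\ref{global}. It is $p$-homogeneous and
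satisfies
\begin{equation}\label{lip}
|W(A)-W(A')|\le C\,(|A|+|A'|)^{p-1}|A-A'| .
\end{equation}

We call a function on $\R^2$ \emph{admissible} if it is smooth with bounded second derivatives. For
a scalar admissible $\psi$ we use the least opening of a paraboloid touching from above, as in the
theory of fully nonlinear equations \cite{CC95}:
\[
\Theta(x):=\min\big\{t\ge0:\psi(y)\le\psi(x)+\nabla\psi(x)\cdot(y-x)+\tfrac t2|y-x|^2
\text{ for all }y\in\R^2\big\},\qquad T:=\max\{\Theta,-\Delta\psi\}.
\]
The eigenvalues of $D^2\psi$ lie in $[-2T,\Theta]$. For $t>0$ let
\[
\phi_t(x):=\tfrac12|x|^2-\psi(x)/t,\qquad X_t:=\nabla\phi_t .
\]
Then $\{\Theta\le t\}$ is the set where $\phi_t$ has a supporting plane, $X_t$ is injective on
$\{\Theta<t\}$, and $0\le\det DX_t\le9$ on $\{T\le t\}$.

For an admissible pair $\Psi=(\psi_1,\psi_2)$ we write $A=D^2\Psi$ and
$\hat\psi_i:=\psi_i\circ S_i^{-1}$. Let $T_i(x)$ be the value at $S_ix$ of the function $T$
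belonging to $\hat\psi_i$. The \emph{defect} of $\Psi$ is
\[
e:=d(A)+\sum_{i=1}^2(T_i-\lambda_i)^2\,T_i^{p-2},
\]
where a term with $T_i=0$ is read as $0$. Note that $T_i^p\le C(\lambda_i^p+e)$ and
$\dist(A,K)^p\le e$.

For $M\in\Sy$, $T>0$ and $1<s<2$ we define
\begin{align*}
j_t(T,M)&:=\one_{\{T\le t\}}\det(I-M/t)-1+\tr M/t,\\
b_s(T,M)&:=\int_0^\infty j_t(T,M)\,t^{s-1}\,dt
=-\frac{T^s}s+\frac{T^{s-1}\tr M}{s-1}+\frac{T^{s-2}\det M}{2-s},
\end{align*}
together with $b_s(0,0):=0$ and $\gamma_s:=[s(s-1)(2-s)]^{-1}$. If $\|M\|\le2T$, then
$\int|j_t|t^{s-1}dt\le C(s)T^s$, which justifies the applications of Fubini's theorem below.

\begin{lemma}\label{pointwise}
Let $s\in\{q,p\}$, and let the eigenvalues of $M\in\Sy$ lie in $[-2T,T]$. With
$d_s:=\|M\|^{s-1}\dist(M,K^0)$ and $y_s:=(T-\|M\|)^2T^{s-2}$ we have
\[
-C\,(d_s+y_s)\ \le\ b_s(T,M)-\gamma_s(2-s+s\alpha)\|M\|^s\ \le\ C\,d_s-c\,y_s .
\]
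\end{lemma}

\begin{proof}
Suppose first that $\dist(M,K^0)<c'\|M\|$ with $c'=c'(p)$ small. Then the eigenvalues of $M$ are
$\lambda=\|M\|\le T$ and $\lambda'\in(-\lambda,0)$, with
$|\lambda'-\alpha\lambda|\le2\dist(M,K^0)$. The claim follows from
\[
b_s(\lambda,M)=\gamma_s\lambda^{s-1}\big((2-s)\lambda+s\lambda'\big),\qquad
b_s(\lambda,M)-b_s(T,M)=\int_\lambda^Tt^{s-3}(t-\lambda)(t-\lambda')\,dt,
\]
because the last integral is comparable to $y_s$. In the remaining case $\|M\|^s\le Cd_s$. Both
$-sb_s$ and $y_s$ equal $T^s+O(T^{s-1}\|M\|)$, and Young's inequality gives the claim.
\end{proof}

The coefficient $2-s+s\alpha$ equals $\delta$ for $s=p$ and is at least $2-2q/p>0$ for $s=q$. The
next lemma controls the contact points which are lost when $\Theta$ is replaced by $T$.

\begin{lemma}\label{peaks}
Let $\psi$ be admissible, $t,\varrho>0$, and $g:=(\Delta\psi+t/2)^-/t$. If
$E\subset\{\Theta\le t<T\}$ is a bounded Borel set and $\int_{E+B_\varrho}g^{q_0}<c\varrho^2$, then
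$|X_t(E)|\le C\int_{E+B_\varrho}g^{q_0}$.
\end{lemma}

\begin{proof}
For $x\in E$ consider
\begin{equation}\label{green}
m(r):=\fint_{\partial B_r(x)}\psi-\psi(x)
=\frac1{2\pi}\int_{B_r(x)}\log\frac r{|y-x|}\,\Delta\psi(y)\,dy .
\end{equation}
Since $\Delta\psi(x)<-t$, the inequality $m(r)\le-tr^2/4$ holds for small $r$. Whenever it holds,
$\Delta\psi\ge-t/2-tg$ and H\"older's inequality give $\int_{B_r(x)}g^{q_0}\ge cr^2$. It therefore
fails for $r=\varrho$, and there is $r=r_x\le\varrho/20$ such that it holds for $r$ but not for
$20r$.

Subtract from $\phi_t$ its supporting plane at $x$. The result is non-negative, and its mean over
$\partial B_{20r}(x)$ is at most $Cr^2$. Its convex envelope is non-negative and subharmonic, hence
at most $Cr^2$ on $B_{10r}(x)$, and so has Lipschitz constant at most $Cr$ on $B_{5r}(x)$. At
$y\in E$ the gradient of this envelope is $X_t(y)-X_t(x)$. Thus
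$|X_t(E\cap B_{5r}(x))|\le Cr^2\le C\int_{B_r(x)}g^{q_0}$, and Vitali's covering lemma finishes the
proof.
\end{proof}

We can now show that $H$ minimizes $\int W$ among Hessians, and that the excess energy controls the
defect.

\begin{proposition}\label{global}
One can choose $\Lambda_0=\Lambda_0(p)$ so that the following holds. If $\delta>0$ and $\Psi$ is
admissible with $\Psi=H$ outside $B$, then
\[
\int_{\R^2}e\,dx\le C\,\cD(\Psi),\qquad\text{where}\quad
\cD(\Psi):=\int_B\big[W(D^2\Psi)-W(D^2H)\big]\,dx .
\]
\end{proposition}

\begin{proof}
Let $\psi=\hat\psi_i$, $R\ge2$ and $\lambda_R:=R^{\alpha-1}$. If $|y|<R(1-\lambda_R/t)$, the function
$\phi_t(x)-y\cdot x$ attains its minimum at a point with $X_t(x)=y$ and $\Theta(x)\le t$. This point
lies in $B_R$, because $X_t(x)=(1-|x|^{\alpha-1}/t)x$ outside $B_R$. With
$E_t:=B_R\cap\{\Theta\le t<T\}$, the area formula gives
\[
\pi R^2\big((1-\lambda_R/t)^+\big)^2\le\int_{B_R\cap\{T\le t\}}\det DX_t\,dx+|X_t(E_t)| .
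\]
As $\int_{B_R}\Delta\psi=2\pi R^2\lambda_R$, this can be written as
\[
\pi R^2\,j_t(\lambda_R,\lambda_RI)\le\int_{B_R}j_t(T,D^2\psi)\,dx+|X_t(E_t)| .
\]
We integrate against $t^{p-1}dt$. The left-hand side becomes
$2\pi\gamma_pR^\delta=\gamma_p\delta\int_{B_R}\|D^2h\|^p$. Since $(\Delta\psi)^-$ has compact
support, Lemma~\ref{peaks} applies with large $\varrho$ and yields
\[
\int_0^\infty|X_t(E_t)|\,t^{p-1}dt
\le C\int\big((\Delta\psi)^-\big)^{q_0}\int_0^{2(\Delta\psi)^-}t^{p-1-q_0}\,dt\,dx
\le C\int\big((\Delta\psi)^-\big)^p\le C\int d(A).
\]
We insert the upper bound of Lemma~\ref{pointwise}, sum over $i$ and let $R\to\infty$. Recalling
$\det S_i=1$, we get
\[
c\int_{\R^2}\sum_i(T_i-\lambda_i)^2T_i^{p-2}\le\cD(\Psi)+(C-\Lambda_0)\int_Bd(A),
\]
with $c,C$ independent of $\Lambda_0$. We take $\Lambda_0:=C+1$.
\end{proof}

Conversely, a small defect gives local upper bounds. For admissible $\Psi$ we set
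\[
a(x,r):=r^2\Big(\fint_{B_r(x)}|A|\Big)^p,\qquad \cE(x,r):=\int_{B_r(x)}e,\qquad
\cW(x,r):=\int_{B_r(x)}W(A).
\]
These quantities ignore affine functions, and the rescaling
$\Psi\mapsto\Psi(x+r\,\cdot)/(\ell r^2)$ divides each of them by $\ell^pr^2$.

\begin{proposition}\label{local}
There is $C_1=C_1(p)\ge2$ such that every admissible $\Psi$ satisfies
\begin{align}
r^2\Big(\fint_{B_r(x)}|A|^q\Big)^{p/q}+\cW(x,r)&\le C_1\big(a(x,2r)+\cE(x,2r)\big),\label{reverse}\\
a(x,2r)&\le C_1\big(a(x,r)+\cE(x,8r)\big).\label{doubling}
\end{align}
\end{proposition}

\begin{proof}
We may take $x=0$ and $r=1$, and normalize the relevant bracket on the right to be $1$.

For \eqref{reverse} we subtract an affine function so that $\|\nabla\Psi\|_{L^2(B_2)}\le C$. Let
$\psi=\hat\psi_i$, and let $\chi\in C_c^\infty(S_iB_2)$ satisfy $0\le\chi\le1$, $\chi=1$ on $S_iB$
and $|\nabla\chi|^2\le C\chi$. Put $J_t:=\one_{\{T\le t\}}\det DX_t$. For almost every $t$,
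injectivity gives $\int\chi(X_t)J_t\le\int\chi$. We expand
$\chi(X_t)=\chi(x-\nabla\psi/t)$ to first order and use
$\int(\chi\Delta\psi+\nabla\chi\cdot\nabla\psi)=0$. This leads to
\[
\int\chi\,j_t(T,D^2\psi)\le\int\frac{\nabla\chi\cdot\nabla\psi}t\,(J_t-1)
+C\int_{S_iB_2}\min\Big\{\frac{|\nabla\psi|}t,\frac{|\nabla\psi|^2}{t^2}\Big\}.
\]
Since $|J_t-1|\le C\min\{1,T/t\}$, integration against $t^{s-1}dt$ gives, for $s\in\{q,p\}$,
\[
\int\chi\,b_s(T,D^2\psi)\le C\int|\nabla\chi||\nabla\psi|\,T^{s-1}+C\int_{S_iB_2}|\nabla\psi|^s
\le C+C\int\chi\,T^{2s-2}.
\]
Take first $s=q$. We have $d_q+y_q\le C(1+d_p+y_p)$ and $T^q\le C(\|D^2\psi\|^q+y_q)$. The lower
bound of Lemma~\ref{pointwise} thus shows $\int\chi T^q\le C+C\int\chi T^{2q-2}$, and
$\int\chi T^q\le C$ follows because $2q-2<q$. Now take $s=p$. As $2p-2\le q$, the same lemma gives
$\delta\int\chi\|D^2\psi\|^p\le C$. This proves \eqref{reverse}.

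For \eqref{doubling} note that $T_1(x_1)\le C$ at some $x_1\in B$. By \eqref{green},
\[
\int_{B_4(x_1)}\log\frac4{|y-x_1|}\,\Delta\psi_1(y)\,dy\le C .
\]
Since $|A|\le C\Delta\psi_1+C'\dist(A,K)\le C\Delta\psi_1+C'e^{1/p}$ and $B_2\subset B_3(x_1)$, we
obtain $\int_{B_2}|A|\le C$.
\end{proof}

\section{Rigidity for vanishing defect}\label{sec-rig}

By a \emph{pole} we mean a field $\ell\,D^2H(\cdot-x_0)$ with $\ell>0$ and $x_0\in\R^2$. A
\emph{model} is a pole or a constant field with value in $K$. We shall see that these are the only
limits of Hessians with vanishing defect. The incompatibility of circles and ellipses enters
through the following observation.

\begin{lemma}\label{algebra}
Let $\{i,k\}=\{1,2\}$ and $\theta\ge0$. Let $\mu$ be a finite measure on $K$ with finite first
moment such that $\mu(\lambda_i>\theta)>0$ and
\begin{equation}\label{balance}
\int_{\{\lambda_i>t\}}(tI-\hat A_i)\,d\mu=0\qquad\text{for all }t\ge\theta .
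\end{equation}
Then $\theta>0$, $\lambda_i$ is not $\mu$-essentially bounded, and
$\mu\text{-}\operatorname{ess\,inf}\lambda_k\le\frac34\theta$.
\end{lemma}

\begin{proof}
The trace of \eqref{balance} reads $\int_{\{\lambda_i>t\}}(2t-(1+\alpha)\lambda_i)\,d\mu=0$. This is
impossible for $t=0$, and also for $t$ slightly below a finite essential supremum of $\lambda_i$.
Comparing the identities for $\theta$ and for $t>\theta$, we see moreover that
$\mu(\theta<\lambda_i\le t)>0$. The trace-free part of \eqref{balance} gives
\[
\int_{\{\theta<\lambda_i\le t\}}\lambda_i\big((n_i\cdot e_1)^2-(n_i\cdot e_2)^2\big)\,d\mu=0 .
\]
So the bracket is non-negative on a subset of positive measure, and also non-positive on such a
subset. By \eqref{arcs}, $\mu(\lambda_k\le\frac34t)>0$ for every $t>\theta$.
\end{proof}

\begin{proposition}\label{compact}
Let $\delta_j\to\delta$ in $[0,\delta_0]$. Let $\Psi_j$ be admissible, with defects $e_j$ formed
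with the parameter $\delta_j$. Suppose that $|D^2\Psi_j|+e_j$ is bounded in $L^1_{\rm loc}(\R^2)$
and that $e_j\to0$ locally in measure. Then a subsequence of $D^2\Psi_j$ converges in
$L^1_{\rm loc}(\R^2)$ to a model.
\end{proposition}

\begin{proof}
By \eqref{reverse}, $D^2\Psi_j$ is bounded in $L^q_{\rm loc}$. After subtracting affine functions
and passing to a subsequence, $\Psi_j\to\Psi$ locally uniformly and weakly in $W^{2,q}_{\rm loc}$,
and $D^2\Psi_j$ generates a Young measure $(\mu_x)$ supported in $K$. We write $A:=D^2\Psi$.

\medskip
\emph{Step 1: The convex envelopes.} In this step we fix $i$ and work in the variable $S_ix$. We
write $\psi_j,\psi$ for the transformed $i$-th components and $\lambda,M$ for $\lambda_i,\hat A_i$.
The functions $\Theta_j$, $T_j$, $\|D^2\psi_j\|$ and the largest eigenvalue of $D^2\psi_j$ differ by
quantities tending to zero locally in measure. Also $(\Delta\psi_j)^-\to0$ in $L^{q_0}_{\rm loc}$.

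Let $t_*\ge0$ be the essential infimum of $\lambda$ with respect to $\mu_x\,dx$. If $t'>t_*$, then
for large $j$ there are points in a fixed disc where $\Theta_j\le t'$. Consequently, for $t$ in a
compact subset of $(t_*,\infty)$, the functions $\phi_{j,t}=\frac12|x|^2-\psi_j/t$ have a common
lower bound of positive quadratic growth. Their supporting planes with bounded slopes therefore
touch only within a fixed disc. It follows that their convex envelopes $v_{j,t}$ converge locally
uniformly to the convex envelope $v_t$ of $\phi_t=\frac12|x|^2-\psi/t$. Moreover, $v_t$ grows at
least quadratically and depends continuously on $t$. Each $v_{j,t}$ is of class $C^{1,1}$, being
the convex envelope of a semiconcave function.

For $t>t_*$ we set
\[
w_t:=t(\phi_t-v_t)\ge0,\qquad\Omega_t:=\{w_t>0\},\qquad
\theta(x):=\inf\{t>t_*:w_t(x)=0\}\in[t_*,\infty].
\]
Here $\psi+w_t$ is the infimum of all paraboloids with Hessian $tI$ lying above $\psi$, and $w_t$ is
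non-increasing in $t$. Hence $\Omega_t=\{\theta>t\}$, and $\theta$ is lower semicontinuous. On compact
subsets of $\Omega_t$ we have $\Theta_j>t$ for large $j$. Thus, for almost every $x$,
\begin{equation}\label{above}
\lambda\ge\theta(x)\qquad\mu_x\text{-almost everywhere}.
\end{equation}
We claim that for every $t>t_*$
\begin{equation}\label{kinetic}
D^2w_t=\int_{\{\lambda>t\}}(tI-M)\,d\mu_x\qquad\text{in the sense of distributions}.
\end{equation}
Both sides are right-continuous in $t$. So we may exclude countably many $t$ and assume that
$\mu_x(\lambda=t)=0$ for almost every $x$. Since
\[
D^2\big[t(\phi_{j,t}-v_{j,t})\big]=\big(tI-D^2\psi_j-tD^2v_{j,t}\big)\one_{\{\Theta_j>t\}}
\]
and $D^2v_{j,t}\ge0$, it suffices to show that $\int_{Z_j}\Delta v_{j,t}\to0$, where
$Z_j:=B_R\cap\{\Theta_j>t\}$ and $R$ is arbitrary.

For $s\in(t,t+1)$ consider $Y(x):=\frac ts\nabla v_{j,t}(x)+(1-\frac ts)x$. This map is Lipschitz
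and injective, and $\det DY\ge\frac ts(1-\frac ts)\Delta v_{j,t}$. It agrees with
$X_{j,s}=\nabla\phi_{j,s}$ on $\{\Theta_j\le t\}$. Every point of $Y(Z_j)$ is the slope of a
supporting plane of $\phi_{j,s}$. It thus equals $X_{j,s}(x)$ for some $x$ with $\Theta_j(x)\le s$,
lying in a disc $B_{R'}$ independent of $j$ and $s$. By the injectivity of $Y$ we have
$\Theta_j(x)>t$. Therefore
\[
\frac{t(s-t)}{s^2}\int_{Z_j}\Delta v_{j,t}\le\int_{B_{R'}\cap\{t<T_j\le s\}}\det DX_{j,s}
+\big|X_{j,s}\big(B_{R'}\cap\{\Theta_j\le s<T_j\}\big)\big| .
\]
The last term tends to zero by Lemma~\ref{peaks} with $\varrho=1$. The determinant in the middle
term is bounded, and it is at most $3(s-t)/s$ up to an error tending to zero in measure. Hence
\[
\limsup_{j\to\infty}\int_{Z_j}\Delta v_{j,t}\le\frac{3s}t\int_{B_{R'}}\mu_x(t\le\lambda\le s)\,dx .
\]
Letting $s\downarrow t$ proves \eqref{kinetic}. From now on we attach the index $i$ to these objects
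when needed, and transport them to the original variable by $S_i$.

\medskip
\emph{Step 2: Strong convergence.} By \eqref{kinetic}, $w_{i,t}\in W^{2,q}_{\rm loc}$, so its
Hessian vanishes almost everywhere on $\{\theta_i\le t\}$. Using rational $t$ and right-continuity,
we find that for almost every $x$ the measure $\mu_x$ satisfies \eqref{balance} with
$\theta=\theta_i(x)<\infty$, for both $i$.

Suppose that $\mu_x(\lambda_i>\theta_i(x))>0$ for one $i$. By Lemma~\ref{algebra}, $\mu_x$ has
unbounded support, so the same holds for both $i$. The lemma and \eqref{above} then give
$0<\theta_1(x)\le\frac34\theta_2(x)\le\frac9{16}\theta_1(x)$, which is absurd. Thus
$\lambda_i=\theta_i(x)$ holds $\mu_x$-almost everywhere. In particular
$\tr\hat A_i=(1+\alpha)\lambda_i$ is $\mu_x$-almost everywhere constant, so the Laplacians
$\Delta\psi_j$ of Step~1 converge strongly in $L^{q_0}_{\rm loc}$. By the Calder\'on--Zygmund
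estimate, $D^2\Psi_j\to A$ in $L^{q_0}_{\rm loc}$. We have obtained, almost everywhere,
\begin{equation}\label{exact}
A\in K,\qquad\lambda_i(A)=\theta_i,\qquad D^2w_t=(tI-M)\one_{\Omega_t},\qquad
D^2v_t=(I-M/t)\one_{\R^2\setminus\Omega_t}.
\end{equation}
Here and below $M=D^2\psi$, and formulas without an index refer to the variable $S_ix$. In
particular $v_t\in C^{1,1}$.

\medskip
\emph{Step 3: In the variable $S_ix$, every component $\cC$ of $\Omega_t$ is a disc.} By
\eqref{exact}, $v_t$ is affine on $\cC$. Since it grows quadratically, $\cC$ is bounded. For $s\ge t$
the non-negative function $w_s$ vanishes on $\partial\cC$. On almost every line of a given direction
it is of class $W^{2,q}_{\rm loc}$, and its derivative vanishes at its zeros. Computing pure second
derivatives along such lines, we find
\begin{equation}\label{component}
D^2(\one_{\cC}w_s)=(sI-M)\one_{\cC\cap\Omega_s}\qquad\text{in }\R^2,\quad s\ge t .
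\end{equation}
For $s>t$ the functions $f_s:=\one_\cC(w_t-w_s)/(s-t)$ vanish outside $\cC$. They satisfy
$D^2f_s\ge-I$, because $M\le sI$ outside $\Omega_s$, with equality on $\cC\cap\Omega_s$. So they are
uniformly Lipschitz. Along a sequence $s\downarrow t$ they converge to a continuous $f$ with
$D^2f=-I$ in $\cC$ and $f=0$ on $\partial\cC$. Hence $\partial\cC$ lies on a circle, and $\cC$ is a
disc.

Integrating \eqref{component}, we also see that Lemma~\ref{algebra} applies to the distribution of
$A$ on $\cC$. Thus, for each component $\cC$ of $\Omega_{i,t}$ and for $k\ne i$,
\begin{equation}\label{each}
A\notin L^\infty(\cC)\qquad\text{and}\qquad\inf_\cC\theta_k\le\tfrac34t .
\end{equation}

\medskip
\emph{Step 4: The components do not accumulate.} Let $P$ be the closed set of points in no
neighbourhood of which $A$ is essentially bounded. We claim that $\theta_1=\theta_2=\infty$ on $P$.

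Let $x\in P$ with $\theta_i(x)<\infty$, and fix $s>\theta_i(x)$. There are points $y_m\to x$ lying in
components $\cC_m$ of $\Omega_{i,s}$. Since $\psi$ is touched from above at $x$ by a paraboloid of
opening less than $s$, the function $v_s$ exceeds its tangent plane at $x$ by at least a positive
multiple of $|y-x|^2$. On $\cC_m$ it coincides with its tangent plane at $y_m$, and these planes
converge to the one at $x$. So the sets $\cC_m$ shrink to $x$. By \eqref{each} and lower
semicontinuity, $\theta_k(x)\le\frac34s$, and hence $\theta_k(x)\le\frac34\theta_i(x)$.

Exchanging $i$ and $k$ gives $\theta_1(x)=\theta_2(x)=0$. Then the subharmonic function $\psi_1$
lies below an affine function on $\R^2$, so it is affine. Thus $A=0$, contrary to $x\in P$. This
proves the claim.

Now let $\cC$ be a component of $\Omega_t$ and $s\ge t$. The compact set $P\cap\overline\cC$ is
contained in $\cC\cap\Omega_s$, and by \eqref{each} it meets every component of $\cC\cap\Omega_s$.
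Hence these components are finite in number.

\medskip
\emph{Step 5: Identification of the limit.} Let $\cC=B_R(x_0)$ be a component of $\Omega_t$, in the
variable $S_ix$. For a harmonic polynomial $f$ put $\mathcal I(s):=\int_{\cC\cap\Omega_s}f$. Testing
the trace of \eqref{component} with $f$ gives
\[
(1-\alpha)\,s\,\mathcal I(s)=(1+\alpha)\int_s^\infty\mathcal I,\qquad\text{whence}\qquad
\mathcal I(s)=(t/s)^{2/(1-\alpha)}\,\mathcal I(t).
\]
The set $\cC\cap\Omega_s$ is a finite union of disjoint discs $B_{R_m}(x_m)$. By the mean value
property, $\sum_mR_m^2f(x_m)=(t/s)^{2/(1-\alpha)}R^2f(x_0)$. Harmonic polynomials take arbitrary
values on finite sets, so there is just one disc, with centre $x_0$ and radius
$(t/s)^{1/(1-\alpha)}R$. Thus $\lambda=\ell|x-x_0|^{\alpha-1}$ on $\cC$ with
$\ell=tR^{1-\alpha}$. The compactly supported function $\one_\cC w_t$ has a radial Laplacian and is
therefore radial. So on $\cC$, $M$ is the Hessian of a radial $W^{2,q}$-function with Laplacian
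$(1+\alpha)\lambda$, which means $M=\ell D^2h(\cdot-x_0)$. As $A_i$ determines $A$ on $K$, the field
$A$ agrees with a pole on every component of every $\Omega_{i,t}$.

If $P$ is empty, then so are all $\Omega_{1,t}$, by \eqref{each}. In this case $\lambda_1$ is
constant, so $A_1$ is bounded and harmonic, and $A$ is constant. Otherwise take $x_0\in P$, in the
original variable. Considering the components which contain $x_0$, we find that $A$ equals one pole
$\ell D^2H(\cdot-x_0)$ on $V_1\cup V_2$, where
\[
V_i:=\{x:\ell\,|S_i(x-x_0)|^{\alpha-1}>t_{*,i}\}.
\]
But $\lambda_i(A)\ge t_{*,i}$ almost everywhere, so $V_1\cup V_2\subset\overline{V_i}$ for both $i$.
Since a disc is not an ellipse with unequal axes, $V_1=V_2=\R^2$.
\end{proof}

\section{Persistence of the pole}\label{sec-pers}

In the next result the hypothesis involves a fixed constant $\eta_0$, whereas the accuracy $\tau$
in the conclusion is arbitrary. This gain will make an iteration possible.

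\begin{proposition}\label{persist}
There are $\eta_0,c_0\in(0,1)$ and $C_0$, depending only on $p$, with the following property. Given
$\tau,\rho\in(0,\frac14)$, there are $\rho_1\in(0,\rho)$ and $\delta\in(0,\delta_0]$ such that for
every admissible $\Psi$ with
\[
\Psi=H\ \text{ outside }B,\qquad\cD(\Psi)+\int_B|D^2\Psi-D^2H|\le\eta_0,
\]
one can find $x\in B_{1/4}$, $r\in[\rho_1,\rho]$ and $\ell>0$ with $\ell^pr^2\ge c_0$ for which
$\tilde A:=\ell^{-1}D^2\Psi(x+r\,\cdot)$ satisfies
\begin{equation}\label{closer}
\int_B|\tilde A-D^2H|\le\tau,\qquad\int_B\big(|\tilde A|^q+W(\tilde A)\big)\le C_0 .
\end{equation}
\end{proposition}

\begin{proof}
For $A=D^2\Psi$ we consider the relative oscillation
\[
\omega(x,r):=\int_{B_r(x)}|A-(A)_{B_r(x)}|\ \Big/\int_{B_r(x)}|A| ,
\]
and we write $\omega^*$ for the same quantity formed with a non-zero model. Let $\varrho(x)$ be the
distance from $x$ to the centre of the model, with $\varrho=\infty$ for constants. Since $D^3H$
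vanishes nowhere, homogeneity and compactness give $C_2=C_2(p)\ge1$ with
\begin{equation}\label{modelosc}
C_2^{-1}\min\{1,r/\varrho(x)\}\le\omega^*(x,r)\le C_2\,r/\varrho(x).
\end{equation}
A constant $\sigma\le1/(4C_2)$ will be fixed in Step~2, and we put $\vartheta:=\sigma/(8C_2^2)$.
After that we choose $\eta_1$, and finally $\eta_0$. All of them are small and depend only on $p$.

\medskip
\emph{Step 1: Good points.} Let $\cW$ also denote the measure $W(A)\,dx$. By
Proposition~\ref{global} we have $\int e\le C\eta_0$ and $\cW(B)\ge\int_BW(D^2H)\ge2\pi$. We call
$x\in B$ \emph{good} if $\cE(x,r)\le\eta_1\cW(x,r)$ for all $r>0$. By Besicovitch's covering theorem,
the other points of $B$ have $\cW$-measure at most $C\eta_0/\eta_1\le1$.

At a good point we have, for all $r>0$,
\begin{equation}\label{good}
a(x,2r)\le2C_1\,a(x,r),\qquad\cE(x,r)\le4C_1^2\eta_1\,a(x,r).
\end{equation}
Indeed, this holds for large $r$ if $\eta_0/\eta_1$ is small, because $r^{-\delta}a(x,r)$ tends to a
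limit which is at least $c$. Suppose it holds for all radii $\ge2r$. Then
$\cE(x,8r)\le C\eta_1a(x,2r)$, which can be absorbed in \eqref{doubling}; this gives the first
inequality for $r$. The second follows from \eqref{reverse}, since
$\cE(x,r)\le\eta_1\cW(x,r)\le2C_1\eta_1a(x,2r)$. In particular $a(x,r)>0$, and
\begin{equation}\label{goodrev}
r^2\Big(\fint_{B_r(x)}|A|^q\Big)^{p/q}+\cW(x,r)\le C\,a(x,r).
\end{equation}

We rescale to $x=0$, $r=1$, $a(0,1)=1$ and apply Proposition~\ref{compact} to sequences with
$\eta_1\to0$. In view of \eqref{good}, this shows that $A$ is as close as we like in $L^1(B)$ to a
model, provided that $\eta_1$ is small. The mean of the modulus of a model over a subdisc of $B$ is
at least $c$ times its mean over $B$. We can therefore fix $\eta_1$ so that for every good $x$ and
every $r>0$ there is a non-zero model with
\begin{equation}\label{approx}
|\omega(y,s)-\omega^*(y,s)|\le\sigma/2\qquad\text{whenever }B_s(y)\subset B_r(x)\text{ and }
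s\ge\vartheta r .
\end{equation}

\medskip
\emph{Step 2: Flat points carry little energy.} Let $\rho_1\le\vartheta$, to be chosen in Step~4.
Let $Z$ be the set of good points $x$ with $\omega(x,r)\le\sigma$ for some $r\ge\rho_1$. For such $x$
and $r$, \eqref{approx} and \eqref{modelosc} give $r/\varrho(x)\le2C_2\sigma$, and then
\[
\omega(x,s)\le2C_2^2\sigma\,s/r+\sigma/2\qquad\text{for }\vartheta r\le s\le r .
\]
In particular $\omega(x,\vartheta r)\le\sigma$. By iteration, $\omega(x,s)\le3C_2^2\sigma$ for all
$s\le\rho_1$. We fix $\sigma$ so small that this implies
\[
\fint_\cQ|A-(A)_\cQ|\le\tfrac1{32}|(A)_\cQ|
\]
for every dyadic square $\cQ$ which meets $Z$ and has diameter at most $\rho_1/2$.

We now use the stopping time argument of John and Nirenberg. In such a square, the maximal dyadic
subsquares $\cQ'$ with $|(A)_{\cQ'}|>2|(A)_\cQ|$ have total area at most $|\cQ|/32$. Those which meet
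$Z$ satisfy $|(A)_{\cQ'}|\le4|(A)_\cQ|$, by the last display for their parents. Repeating the
argument inside them, we get
\[
\big|Z\cap\cQ\cap\{|A|>2\cdot4^k|(A)_\cQ|\}\big|\le32^{-k}|\cQ|\qquad\text{for all }k\ge0 .
\]
Hence $\int_{Z\cap\cQ}|A|^p\le C|\cQ|\,|(A)_\cQ|^p$. Since $\int_{B_2}|A|\le C$, summation over
squares of size comparable to $\rho_1$ yields
\begin{equation}\label{flat}
\cW(Z)\le C\delta\int_Z|A|^p+\Lambda_0\int e\le C(p,\rho_1)\,\delta+C\eta_0\le2,
\end{equation}
provided that $\delta$ is small in terms of $p$ and $\rho_1$.

\medskip
\emph{Step 3: The remaining energy is concentrated.} The set $Y$ of good points outside $Z$ thus
satisfies $\cW(Y)\ge2\pi-3\ge1$. If $|x|\ge\frac14$, comparison with the pole $D^2H$ gives
$\omega(x,\vartheta)\le4C_2\vartheta+C\eta_0\le\sigma$. So $Y\subset B_{1/4}$.

Let $x,y\in Y$ be distinct and $r:=2|x-y|$, and take the model from \eqref{approx}. One of the two
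points, say $x'$, has $\varrho(x')\ge r/4$. Then
$\omega(x',\vartheta r)\le4C_2\vartheta+\sigma/2\le\sigma$, which forces $\vartheta r<\rho_1$. Hence,
for any fixed $x\in Y$, we have $Y\subset B_{\rho_1/\vartheta}(x)$, and \eqref{goodrev} gives
\begin{equation}\label{mass}
a(x,r)\ge c\qquad\text{for all }r\ge\rho_1/\vartheta .
\end{equation}

\medskip
\emph{Step 4: Choice of the scale.} Given a radius $r$, set
$\ell:=\fint_{B_r(x)}|A|\big/\fint_B|D^2H|$. Then $\ell^pr^2$ is comparable to $a(x,r)$, and the
second inequality in \eqref{closer} follows from \eqref{goodrev}. There is $R=R(p,\tau)\ge2$ such
that the first one holds whenever $x$ is good and
\[
\int_{B_{Rr}(x)\setminus B_{r/R}(x)}e\le\frac{a(x,r)}R,\qquad\omega(x,s)>\sigma\ \text{ for all }
s\in[r/R,r].
\]
Otherwise we take counterexamples with $R\to\infty$ and arbitrary parameters $\delta$. By
\eqref{good}, Proposition~\ref{compact} applies to the rescaled fields $\tilde A$. The limit model
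satisfies $\omega^*(0,s)\ge\sigma$ for all $s\le1$, so it is a pole centred at $0$. By the choice of
$\ell$ it equals $D^2H$. As $D^2H$ depends continuously on $\delta$ in $L^1(B)$, this is a
contradiction.

Finally, consider $r_k:=\rho R^{-2k}$ for $k=1,\dots,J$, and set
$\rho_1:=\vartheta\rho R^{-2J-1}$. The corresponding annuli are disjoint, so one of them carries
defect at most $C/J$. By \eqref{mass} and $x\notin Z$, both conditions above hold for this $r_k$ if
$J=J(p,\tau)$ is large. Also $\ell^pr_k^2\ge c_0$. This fixes $\rho_1$, and $\delta$ is then chosen
according to \eqref{flat}.
\end{proof}

Enlarging $C_0$, we assume that $\int_B(|D^2H|^q+W(D^2H))\le C_0$ for all
$\delta\in(0,\delta_0]$. To get back from \eqref{closer} to the hypothesis of the proposition, we
need a cut-off whose cost is uniform in $\delta$.

\begin{lemma}\label{glue}
Given $C_*,\eta>0$, there is $\tau>0$, independent of $\delta\in(0,\delta_0]$, with the following
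property. Let $\Psi$ be smooth in $B$ with $\int_B|D^2\Psi-D^2H|\le3\tau$ and
$\int_B(|D^2\Psi|^q+W(D^2\Psi))\le C_*$. Then there is $\Phi\in W^{2,p}(\R^2,\R^2)$, compactly
supported in $B$, such that $H+\Phi$ is admissible, $D^2(H+\Phi)=D^2\Psi$ on $B_{1/2}$,
$\int_B|D^2\Phi|\le\eta$, and
\[
\cD(H+\Phi)\le\int_B\big[W(D^2\Psi)-W(D^2\Psi-D^2\Phi)\big]+\eta .
\]
\end{lemma}

\begin{proof}
Write $A=D^2\Psi$. After subtracting an affine function, $\|\Psi-H\|_{W^{1,2}(B)}\le C\tau$. Divide
$B_{3/4}\setminus B_{1/2}$ into $k$ annuli of equal width. One of them, $\Gamma$, satisfies
$\int_\Gamma(1+|A|^q+W(A))\le(\pi+C_*)/k$. Let $\Phi:=\chi(\Psi-H)$, where the cut-off function
$\chi$ passes from $1$ to $0$ across $\Gamma$. Then $\int|D^2\Phi|\le Ck^2\tau$.

Outside $\Gamma$ the integrands on the two sides of the asserted inequality agree. On $\Gamma$, both
$D^2(H+\Phi)$ and $D^2\Psi-D^2\Phi$ have the form $\zeta A+E$ with $0\le\zeta\le1$ and
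$\int_\Gamma|E|^2\le C/k+Ck^4\tau^2$. By homogeneity, \eqref{lip} and $2p-2\le q$,
\[
W(\zeta A+E)\le W(A)+C(|A|+|E|)^{p-1}|E|\le W(A)+C\big(1+|A|^q+|E|^2\big).
\]
We choose first $k$ large and then $\tau$ small.
\end{proof}

\section{An example for unboundedness}\label{sec-ex}

It remains to pass from Hessians to general gradients, and from $W$ to an integrand satisfying
\eqref{ass}. For the smoothing we borrow the regularized maximum, familiar from Richberg's
approximation of plurisubharmonic functions \cite{Ric68}.

\begin{lemma}\label{smooth}
Let $g\ge0$ be quasiconvex and positively $p$-homogeneous, and let $\eps>0$. There is $F$ satisfying
\eqref{ass}, for some $\nu$ and $L$, with $|F(z)-g(z)|\le\eps\jap z^p$ for all $z$.
\end{lemma}

\begin{proof}
Let $\kappa\in(0,1)$ be small. For $k\ge0$ let $g^k$ be the mollification of $g$ at scale
$\kappa2^k$. Since $g$ is locally Lipschitz and homogeneous,
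$|g^k(z)-g(z)|\le C_g\kappa2^{kp}\jap{2^{-k}z}^{p-1}$. Take cut-off functions
$\chi_k=\chi(2^{-k}\cdot)$ for $k\ge1$, where $\chi=1$ on $\{1\le|z|\le2\}$ and $\chi$ is supported in
$\{\frac12<|z|<4\}$. Let $\chi_0$ equal $1$ on $\{|z|\le2\}$ and be supported in $\{|z|<4\}$. We set
\[
g_k(z):=g^k(z)+\tfrac\eps2\jap z^p+(C_g+2)\,\kappa2^{kp}\,(2\chi_k(z)-1)\jap{2^{-k}z}^{p-1}.
\]
The Hessian of the last term is bounded by $C(g)\kappa\jap z^{p-2}$. So
$g_k-\frac\eps4\jap\cdot^p$ is quasiconvex for all $k$ if $\kappa$ is small. With independent random
variables $Y_k$, having a common smooth density supported in $[-1,1]$, we define
\[
F(z):=\mathbb E\,\sup_{k\ge0}\big(g_k(z)+\kappa2^{kp}Y_k\big).
\]
The $k$-th term is larger than $g+\frac\eps2\jap\cdot^p$ where $\chi_k=1$, and smaller where
$\chi_k=0$. So only indices with $2^k$ comparable to $\jap z$ compete, and
\[
g+\tfrac\eps2\jap\cdot^p\le F\le g+\big(\tfrac\eps2+C(g)\kappa\big)\jap\cdot^p .
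\]
Suprema and averages preserve quasiconvexity, so $F-\frac\eps4\jap\cdot^p$ is quasiconvex. Where
$\jap{2^mz}$ is comparable to $2^m$, the function $2^{-mp}F(2^mz)$ is a mollified maximum of boundedly
many smooth functions, with bounds on all derivatives that are uniform in $m$. This gives
$|D^kF|\le L_k\jap\cdot^{p-k}$ for every $k$.
\end{proof}

We write $z\in\R^{4\times2}$ as a pair of $2\times2$ blocks $z_1,z_2$. Let $z^s\in\Sy^2$ be the pair
of their symmetric parts and $\curl z:=((z_i)_{21}-(z_i)_{12})_{i=1,2}\in\R^2$. Given
$f\in L^p(B,\R^2)$, the equation $\curl D\zeta=f$ has a solution with
$\|D\zeta\|_{L^p}\le C\|f\|_{L^p}$. The Newtonian potential provides one that is smooth in $B$ if $f$
is. If $\int_Bf=0$, Bogovski\u\i's operator \cite{Bog79} provides one in $W^{1,p}_0$, which lies in
$C_c^\infty(B)$ if $f$ does.

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1: Choice of the parameters.} Let $C_*:=C_0+3$. Let $\tau<\frac14$ be given by
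Lemma~\ref{glue} for $\eta=\eta_0/3$. By Poincar\'e's inequality we may also assume that
$\int_B|Dv-DU|\le2\tau$ implies $\int_B|v|\ge c$. We choose $\rho<\frac14$ with
\begin{equation}\label{rho}
\rho^{\,2-p-p\beta}\le c_0/2,\qquad4C_*\,\rho^{\,2(p-1)/p}\le c_0/2 ,
\end{equation}
and take $\rho_1$ and $\delta$ from Proposition~\ref{persist}. This fixes $W$ and $U$, and
$U\in W^{1,p}(B,\R^4)$ because $\delta>0$. For $\Lambda\ge1$ we define
\[
G(z):=W(z^s)+\Lambda|\curl z|^p\ \ge\ c(p,\delta)\,|z|^p .
\]
We say that a map $v$ is \emph{near the pole} if
\[
\int_B|Dv-DU|\le2\tau\qquad\text{and}\qquad\int_B\big(|Dv|^q+G(Dv)\big)\le C_0+2 .
\]
In Steps 2 and 3, $o(1)$ stands for a quantity tending to zero as $\Lambda\to\infty$ and $\eps\to0$,
uniformly in $v$.

\medskip
\emph{Step 2: One step of the iteration.} Let $v$ be smooth in $B$ and near the pole, and suppose
that
\begin{equation}\label{almost}
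\int_BG(Dv)\le(1+\eps)\int_BG(Dv+D\varphi)+4\eps\qquad\text{for all }\varphi\in W^{1,p}_0(B,\R^4).
\end{equation}
We claim that for large $\Lambda$ and small $\eps$ there are $x\in B_{1/4}$, $r\in[\rho_1,\rho]$ and
$\ell$ with $\ell^pr^2\ge c_0$ such that $v(x+r\,\cdot)/(\ell r)$ is again near the pole.

The norm $\|Dv\|_{L^p}$ is bounded independently of $\Lambda$, and $f:=\curl Dv$ satisfies
$\Lambda\|f\|_{L^p}^p\le C_*$. So there is $\Psi$, smooth in $B$, with
$\|Dv-D^2\Psi\|_{L^p}=o(1)$. Lemma~\ref{glue} applies to $\Psi$ and provides $\Phi$. We test
\eqref{almost} with $\varphi=-\nabla\Phi$. This does not change the curl, so by \eqref{lip}
\[
\int_B\big[W(D^2\Psi)-W(D^2\Psi-D^2\Phi)\big]\le o(1).
\]
Thus $H+\Phi$ satisfies the hypothesis of Proposition~\ref{persist}. We obtain $x,r,\ell$ with
$B_r(x)\subset B_{1/2}$ such that \eqref{closer} holds for $\tilde A=\ell^{-1}D^2\Psi(x+r\,\cdot)$.

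It remains to bound the curl term on $B_r(x)$. The constant $\bar f:=\fint_B\one_{B_r(x)}f$
satisfies $\|\bar f\|_{L^p(B)}\le\rho^{2(p-1)/p}\|f\|_{L^p}$. Take $\zeta\in W^{1,p}_0$ with
$\curl D\zeta=\one_{B_r(x)}f-\bar f$ and $\|D\zeta\|_{L^p}=o(1)$. Testing \eqref{almost} with
$-\zeta$ gives
\[
\Lambda\int_B|f|^p\le\Lambda\int_B\big|\one_{B\setminus B_r(x)}f+\bar f\big|^p+o(1)
\le\Lambda\int_{B\setminus B_r(x)}|f|^p+4C_*\rho^{2(p-1)/p}+o(1).
\]
By \eqref{rho}, $\Lambda\int_{B_r(x)}|f|^p\le c_0\le\ell^pr^2$. After rescaling, the curl term
therefore contributes at most $1$, and the gradient differs from $\tilde A$ by $o(1)$ in $L^p$.
Together with \eqref{closer} this proves the claim.

\medskip
\emph{Step 3: Start of the iteration.} For large $\Lambda$ and small $\eps$, every
$v\in W^{1,p}(B,\R^4)$ with
\begin{equation}\label{start}
\dist\big(v,\,U+W^{1,p}_0\big)<\eps,\qquad\int_BG(Dv)<\int_BW(D^2H)+\eps
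\end{equation}
is near the pole. To see this, we approximate $v$ by a smooth map which equals $U$ near
$\partial B$, and remove its curl with Bogovski\u\i's operator. This gives an admissible $\Psi$ with
$\Psi=H$ outside $B$, $\|Dv-D^2\Psi\|_{L^p(B)}=o(1)$ and $\cD(\Psi)\le o(1)$. The only model which
equals $D^2H$ outside $B$ is $D^2H$. So Propositions~\ref{global} and~\ref{compact} show that
$D^2\Psi-D^2H=o(1)$ in $L^1$. By the $L^p$-bound the same holds in $L^q$, and the assertion follows.

We now fix $\Lambda$ and $\eps$ such that Steps 2 and 3 apply.

\medskip
\emph{Step 4: The integrand.} Let $g$ be the quasiconvex envelope of $G$. It is positively
$p$-homogeneous, and $c(p,\delta)|z|^p\le g\le G$. By Lemma~\ref{smooth} we can choose $F$ satisfying
\eqref{ass} so close to $g$, and then $Q>1$ so close to $1$ and $\eps_0<\eps$ so small, that every
$Q$-minimizer $u$ as in the theorem satisfies $\int_Bg(Du)<\int_BW(D^2H)+\eps$ and
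\begin{equation}\label{gmin}
\int_{B'}g(Du)\le(1+\eps)\int_{B'}g(Du+D\varphi)+\eps|B'|
\end{equation}
for all discs $B'\subset B$ and all $\varphi\in W^{1,p}_0(B',\R^4)$.

Fix such a $u$. We use two standard facts \cite[Chapters 8 and 9]{Dac08}. First, $\int g(Dw)$ is
weakly lower semicontinuous in $W^{1,p}$ on bounded open sets. Second, there are
$u_j\in u+W^{1,p}_0$ with $u_j\rightharpoonup u$ and $\int_BG(Du_j)\to\int_Bg(Du)$. After a
perturbation tending to zero in $W^{1,p}$, the $u_j$ are smooth. They satisfy \eqref{start} for large
$j$. The two facts also imply that $G(Du_j)\,dx\to g(Du)\,dx$ weakly as measures on $\overline B$.

We claim that there are $\kappa_j\to0$ with
\begin{equation}\label{Gmin}
\int_{B'}G(Du_j)\le(1+\eps)\int_{B'}G(Du_j+D\varphi)+\eps|B'|+\kappa_j
\end{equation}
for all $B'$ and $\varphi$ as above. Otherwise, along a subsequence, discs $B'_j$ and maps $\varphi_j$
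violate this inequality with a fixed positive number in place of $\kappa_j$. By coercivity the
$\varphi_j$ are bounded in $W^{1,p}$. The discs cannot shrink to a point, since the left-hand side
would tend to zero. So we may assume that $B'_j\to B'$ and
$\varphi_j\rightharpoonup\varphi\in W^{1,p}_0(B')$. The left-hand side tends to $\int_{B'}g(Du)$, and
$\liminf\int_{B'_j}G(Du_j+D\varphi_j)\ge\int_{B'}g(Du+D\varphi)$. This contradicts \eqref{gmin}.

\medskip
\emph{Step 5: Conclusion.} Fix $m$, and let $j$ be so large that \eqref{start} holds for $u_j$ and
$\kappa_j\le\eps c_0^m/2$. We construct discs $B^k=B_{r_k}(x_k)$ and numbers $\ell_k$, for
$0\le k\le m$, such that $B^0=B$, $\ell_0=1$,
\[
B^{k+1}\subset B_{r_k/2}(x_k),\qquad\rho_1\le r_{k+1}/r_k\le\rho,\qquad\ell_k^pr_k^2\ge c_0^k,
\]
and such that $v_k:=u_j(x_k+r_k\,\cdot)/(\ell_kr_k)$ is near the pole. For $k=0$ this is Step~3. Given
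$v_k$, we have $\ell_k\ge1$ by \eqref{rho}. Dividing \eqref{Gmin} for $B'=B^k$ by $\ell_k^pr_k^2$, we
find that $v_k$ satisfies \eqref{almost}. Step~2 then provides $v_{k+1}$.

By the choice of $\tau$, by $r_k\le\rho^k$ and by \eqref{rho},
\[
r_k^\beta\fint_{B^k}|u_j|\ \ge\ c\,\ell_kr_k^{1+\beta}\ \ge\
c\,\big(c_0^k\,r_k^{-(2-p-p\beta)}\big)^{1/p}\ \ge\ c\,2^{k/p}.
\]
The discs depend on $j$, but along a diagonal subsequence they converge for every $k$. Since
$u_j\to u$ in $L^1$, we obtain an infinite nested sequence of discs, with the same bounds on the
ratios of their radii, such that $r_k^\beta\fint_{B^k}|u|\ge c\,2^{k/p}$. They shrink to a point of
$\overline{B_{1/2}}$. For $2r_k\le r\le2r_{k-1}$, the disc of radius $r$ about this point contains
$B^k$, and $r\le2r_k/\rho_1$. This proves \eqref{blowup} at that point.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In (i) we have $(1-\eps/\nu)F\le f\le(1+\eps/\nu)F$. For small $\eps$, minimizers for $f$ are
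therefore $Q$-minimizers for $F$.

For (ii) we split $z\in\R^{N\times n}$ into its upper left $4\times2$ block $z'$ and the remaining
entries $z''$. With $F_1:=F-\frac\nu2\jap\cdot^p$ we set
\[
\tilde F(z):=\big(F_1(z')^{2/p}+|z''|^2\big)^{p/2}+\tfrac\nu2\jap z^p .
\]
The first term is the $\ell^{2/p}$-norm of the pair of non-negative quasiconvex functions $F_1(z')$
and $|z''|^p$, so it is quasiconvex. Since $F_1^{2/p}$ is comparable to $\jap{z'}^2$ and has bounded
second derivatives, $\tilde F$ satisfies \eqref{ass} with new constants. Moreover
$\tilde F(z)\ge F(z')$, with equality for $z''=0$. Let $u$ be a minimizer from Theorem~\ref{main}.
By Fubini's theorem, $x\mapsto(u(x_1,x_2),0)$ minimizes $\int\tilde F(Dw)$ on
$B\times(0,1)^{n-2}$ with respect to its own boundary values.
\end{proof}

\begin{remark}
The proof uses two planar copies of the pole, and it does not decide whether discontinuous
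minimizers exist for $n=2$ and $N\in\{2,3\}$. It also does not address the question raised in
\cite{Bec09} about integrands $f(x,u,Du)$ which are convex in the gradient variable. Here the
singularity is caused by the lack of convexity alone.
\end{remark}

\end{document}
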